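\documentclass[12pt,reqno]{amsart}
\usepackage{mathtools,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddbar}{\partial\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Real-time flow and Bergman geodesics]{Real-time Hamiltonian flow and
$C^2$ convergence of Bergman geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two positively curved metrics on an ample line bundle are joined by a
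Monge--Amp\`ere geodesic and, at each quantum level $k$, by a Bergman geodesic.
The latter converge uniformly to the former. Song and Zelditch proved
convergence in $C^2$, and hence convergence of the K\"ahler metrics, for
torus-invariant data on toric manifolds.

We remove the symmetry. On any polarized manifold, the Bergman geodesics
converge in $C^2$, in space and time, whenever the Monge--Amp\`ere geodesic is
nondegenerate and of class $C^4$. This covers an open set of pairs of endpoints.
We also compute the first correction, which is an integral over complete orbits
of the real-time Hamiltonian flow generated by the initial velocity.

From this formula we deduce that convergence in $C^\infty$ fails, already for a
real-analytic geodesic on an elliptic curve. Finally, we show that the Toeplitz
approximation of the initial value problem, proposed by Rubinstein and Zelditch,
need not converge to the geodesic throughout its smooth lifespan.
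\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $L$ be an ample line bundle on a compact connected complex manifold $X$ of
dimension $n$, and let $\phi_0,\phi_1$ be smooth metrics on $L$ of positive
curvature. There are two natural ways of joining them. The classical one is the
geodesic $\phi_s$ of the Mabuchi metric, which solves the homogeneous
Monge--Amp\`ere equation \cite{Se92,Do99}
\begin{equation}\label{geo}
\ddot\phi-|\dbar\dot\phi|^2_{\omega_s}=0,\qquad \omega_s=i\ddbar\phi_s .
\end{equation}
The quantum one uses the two $L^2$ products that $\phi_0$ and $\phi_1$ induce on
$H^0(X,L^k)$. If $(\sigma_j)$ is orthonormal for the first and orthogonal for
the second, with squared norms $e^{-\lambda_j}$, the \emph{Bergman geodesic} is
\begin{equation}\label{berg}
\phi^{(k)}_s=\frac1k\log\Big(\Big(\frac{2\pi}k\Big)^n
\sum_je^{s\lambda_j}|\sigma_j|^2\Big),\qquad 0\le s\le1 .
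\end{equation}

The expectation that $\phi^{(k)}$ approximates $\phi$ goes back to Donaldson
\cite{Do01}, Arezzo and Tian \cite{AT03}, and Phong and Sturm \cite{PS06}. The
last authors proved convergence of the upper envelopes, and Berndtsson
\cite{Be09} obtained uniform convergence with a rate. For a single metric much
more is true: Tian \cite{Ti90} proved that Bergman potentials converge in $C^2$,
and the convergence is now known to hold in $C^\infty$. It is convergence in
$C^2$ that makes the K\"ahler metrics themselves converge. The problem is whether
these statements persist along a geodesic.

Some regularity has to be assumed. The weak geodesic of Chen \cite{Ch00} always
exists, but Lempert and Vivas \cite{LV13} showed that it need not be a classical
solution. For regular geodesics, Song and Zelditch \cite{SZ10} proved $C^2$
convergence for torus-invariant metrics on toric manifolds, and Feng \cite{Fe12}
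treated torus-invariant metrics on abelian varieties. In these cases the symmetry
diagonalizes all the $L^2$ products at once, and the Legendre transform
linearizes \eqref{geo}. Without symmetry, Deleporte and Zelditch \cite{DZ}
treated the initial value problem for real-analytic data and short time. To our
knowledge, $C^2$ convergence of \eqref{berg} on a general polarized manifold has
remained open.

Our approach has a parallel in the work of Ferreira, Hilgert, Mour\~ao and Nunes
\cite{FHMN} on noncompact symmetric spaces. They replace the imaginary-time
transport of a polarization by its transport in real time, follow the canonical
form along the flow, and lift the result to the bundle of quantum Hilbert spaces.
At infinite time the lift differs from the Fourier--Helgason transform only by
scalar factors. A solution of \eqref{geo} is the imaginary-time transport of a
K\"ahler polarization by the Hamiltonian $\dot\phi_0$. We also follow this
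transport in real time. The evolution of the canonical form accounts for the leading
curvature of the quantum bundle. What remains is again a scalar factor, which
accumulates along the entire real-time orbit.

Call a geodesic \emph{regular} if it is of class $C^4$ on $[0,1]\times X$, has
smooth endpoints, and $\omega_s>0$ for all $s$. Let $\theta_t$ be the
Hamiltonian flow of $\frac12\dot\phi_0$, let $F_s$ be the diffeomorphisms with
$F_s^*\omega_s=\omega_0$ attached to the geodesic, and let $\mu$ be its
Kodaira--Spencer tensor (see Sections \ref{sec-def} and \ref{sec-flow}). Our main
results are the following.

\medskip
\noindent{\bf Theorem A} (Theorems \ref{thm-C0} and \ref{thm-C2}, in Section
\ref{sec-quantum}). \emph{If $\phi$ is a regular geodesic, then
$\phi^{(k)}-\phi\to0$ in $C^2([0,1]\times X)$. Moreover, $k(\phi^{(k)}-\phi)$
converges uniformly to the function $a$ given by}
\begin{equation}\label{amp}
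a(s,F_s(y))=-\frac12\int_0^1\!\!\int_{-\infty}^{\infty}\Gamma(s,s',t)\,
|\mu|^2\big(s',F_{s'}\theta_t(y)\big)\,dt\,ds',
\end{equation}
\emph{where $\Gamma$ is the Green function \eqref{green} of the strip.}

\medskip
Chen, Feldman and Hu \cite{CFH} proved that every smooth positively curved metric
has a $C^5$ neighborhood in which any two smooth metrics are joined by a
nondegenerate geodesic of class $C^4$. Theorem A therefore applies to an open set
of pairs $(\phi_0,\phi_1)$ containing the diagonal, on every polarized manifold.

For toric data $|\mu|^2$ is constant along $\theta_t$, and the dynamics
disappears from \eqref{amp}. In general it does not, and this has a consequence
with no counterpart for a single metric.

\medskip
\noindent{\bf Theorem B} (Theorem \ref{thm-loss}, in Section \ref{sec-loss}).
\emph{There are a real-analytic regular geodesic on an elliptic curve and an
integer $l$ such that $\phi^{(k)}-\phi$ is unbounded in $C^l([0,1]\times X)$.}

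\medskip
Thus Tian's theorem extends to regular geodesics, and its $C^\infty$ refinement
does not. It is essential in Theorem A that both endpoints are prescribed.
Rubinstein and Zelditch \cite{RZ12} conjectured that exponentiating the Toeplitz
operator of $\dot\phi_0$ solves the initial value problem for as long as a smooth
solution exists. We consider the conjecture in the form that these quantum
potentials converge to that solution.

\medskip
\noindent{\bf Theorem C} (Theorem \ref{thm-ivp}, in Section \ref{sec-ivp}).
\emph{There is a smooth nondegenerate geodesic ray on an elliptic curve to which
the quantum potentials of Rubinstein and Zelditch fail to converge, at every
sufficiently large time.}

\medskip
We say nothing about degenerate geodesics, and we do not determine the largest
$l$ for which convergence in $C^l$ always holds.

Several ingredients are due to others. The exact curvature formula in Section
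\ref{sec-curv} is Berndtsson's \cite{Be11}, and its expansion for smooth families
was studied in \cite{MZ23,WZ21}. That half-forms cancel the leading curvature is
known from the work of Charles \cite{Cha07}. The comparison principle of Section
\ref{sec-comp} goes back to Coifman and Semmes \cite{CS93}. Berndtsson
\cite{Be18} and Finski \cite{Fi25} have related the numbers $\lambda_j$ to the
Toeplitz operator of $\dot\phi_0$. The resonance behind Theorem B is akin to the
one that Hu \cite{Hu21} used to obstruct higher regularity of the geodesic
itself. From \cite{FHMN} we take the emphasis on real time, but none of the theorems.

\section{Preliminaries}

\subsection{Notation}
Metrics on line bundles are written as local weights, so that the squared norm of
a section $u$ is $|u|^2e^{-\phi}$. All $C^m$ norms are taken in a fixed finite
family of charts and frames, and $\|\cdot\|_0$ is the uniform norm. The letter
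$C$ denotes constants that may depend on the geodesic but not on $k$. In
addition:

$K_X$ is the canonical bundle, and $d\lambda$ is Lebesgue measure in a chart;

a weight $\psi$ on $K_X^{-1}$ is the same as a volume form $e^{-\psi}d\lambda$;

$E_k=H^0(X,L^k)$;

$H_\Phi(u)=\int_X|u|^2e^{-\Phi}d\lambda$ is the Hermitian form on $E_k$ defined
by a weight $\Phi$ on $L^k\otimes K_X^{-1}$;

$B_H(x)=\sup_u|u(x)|^2/H(u)$ is the Bergman function of a Hermitian form $H$, in
a local frame;

$\tau=(s+it)/2$, so that $\partial_\tau=\partial_s-i\partial_t$. Functions of
$(s,x)$ are regarded as functions of $(\tau,x)$ independent of $t$.

\subsection{Basic definitions}\label{sec-def}
Let $\Phi_s$ be a path of weights with $g=(\Phi_{i\bar j})>0$. Put
\[
W_\Phi=g^{i\bar j}\dot\Phi_{\bar j}\,\partial_i,\qquad
\mu_\Phi=\dbar W_\Phi,\qquad
c(\Phi)=\ddot\Phi-g^{i\bar j}\dot\Phi_i\dot\Phi_{\bar j}.
\]
The norm $|\mu_\Phi|$ is taken with respect to $g$, and it does not change when
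$\Phi$ is multiplied by a positive constant. The number $c(\Phi)$ is the minimum
of the complex Hessian of $\Phi$ in $(\tau,x)$ over all lifts of $\partial_\tau$.
It is attained at $\partial_\tau-W_\Phi$. Equation \eqref{geo} means $c(\phi)=0$.

Until the end of Section \ref{sec-loss}, $\phi$ is a regular geodesic,
$W=W_\phi$ and $\mu=\mu_\phi$. We define weights $\psi^0_s$ on $K_X^{-1}$ by
\[
e^{-\psi^0_s}d\lambda=\omega_s^n/n! .
\]
The two $L^2$ products of the introduction are $H_{k\phi_0+\psi^0_0}$ and
$H_{k\phi_1+\psi^0_1}$. They are the endpoints of the path
\[
G_s\Big(\sum_jc_j\sigma_j\Big)=\sum_je^{-s\lambda_j}|c_j|^2,
\]
and $k\phi^{(k)}_s=\log\big((2\pi/k)^nB_{G_s}\big)$. We write $\Lambda$ for the
operator with $\Lambda\sigma_j=\lambda_j\sigma_j$.

\subsection{Bergman kernels}
The first fact that we need is Tian's peak section estimate \cite{Ti90}. We
recall its proof in order to record the uniformity.

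\begin{lemma}\label{lem-peak}
Let $\Phi$ be a weight on $L^k\otimes K_X^{-1}$ with $\|\Phi/k\|_{C^3}\le M$ and
$i\ddbar\Phi\ge k\omega_0/M$. Then, for large $k$ and with constants depending
only on $M$,
\[
B_{H_\Phi}e^{-\Phi}d\lambda
=\frac{(i\ddbar\Phi)^n}{(2\pi)^n\,n!}\,\big(1+O(k^{-1/3})\big).
\]
\end{lemma}

\begin{proof}
Choose coordinates and a frame at the given point with
$\Phi=k|z|^2+O(k|z|^3)$. On the ball of radius $r=k^{-1/2}\log k$ the error term
is $O(k^{-1/2}\log^3k)$. The mean value inequality on this ball gives
$B_{H_\Phi}(0)\le(k/\pi)^n(1+O(k^{-1/3}))$.

For the reverse inequality, cut off the local section $1$ between the radii $r/2$
and $r$. Its $\dbar$ has $L^2$ norm $O(k^{-N})$ for every $N$. By H\"ormander's
estimate, the same is true of the correction that makes it holomorphic. The
correction is holomorphic on the smaller ball, so its value at $0$ is also
$O(k^{-N})$.
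\end{proof}

The second fact concerns the fixed smooth metric $\phi_0$. Let $\Pi_0$ be the
orthogonal projection onto $E_k$ for the weight $k\phi_0+\psi^0_0$. By
\cite{MM15}, its kernel satisfies
\begin{equation}\label{decay}
|\Pi_0(x,y)|\le Ck^ne^{-c\sqrt k\,d(x,y)}
\end{equation}
for some $c>0$, where $d$ is the distance of $\omega_0$.

\section{Hamiltonian flow and a family of polarizations}

\subsection{Strategy}
The forms $H_{k\phi_s+\psi_s}$ make $E_k$ into a Hermitian bundle over the strip
$0\le s\le1$, while $G_s$ is the flat metric with the prescribed boundary values.
We look for volume forms $e^{-\psi_s}d\lambda$ that make the first bundle almost
flat. The curvature of order $k$ vanishes by \eqref{geo}. The curvature of order
one vanishes if $\psi$ solves a linear equation along the real and imaginary time
directions of a single flow. We now describe that flow.

\subsection{The flow in real and imaginary time}\label{sec-flow}
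Consider the real vector fields
\[
S=\partial_s-\Re W,\qquad T=\Im W,
\]
which are of class $C^2$. The restriction $T_s$ of $T$ to a fiber satisfies
$\iota_{T_s}\omega_s=\frac12d\dot\phi_s$. Let $\theta_t$ be the flow of $T_0$,
let $F_s$ be the isotopy generated by $-\Re W$, and put
$f_{s,t}=F_s\circ\theta_t$. These maps are of class $C^2$. For a function or a
weight $b$ on $[0,1]\times X$, put
\[
\cL b=\ddbar b(V,\bar V),\qquad V=\partial_\tau-W=S-i(\partial_t+T),
\]
where $\ddbar$ is taken in $(\tau,x)$.

\begin{proposition}\label{prop-flow}
One has $f_{s,t}^*\omega_s=\omega_0$, and $f_{s,t}(y)$ is holomorphic in $s+it$.
If $b$ is a $C^2$ function and $\tilde b(s,y)=b(s,F_s(y))$, then
\begin{equation}\label{straight}
(\cL b)(s,F_s(y))=(\partial_s^2+T_0^2)\,\tilde b(s,y).
\end{equation}
\end{proposition}

\begin{proof}
This is the Monge--Amp\`ere foliation of \cite{Se92,Do99}. By \eqref{geo}, the
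kernel of the closed form $i\ddbar\phi$ on the product of the strip with $X$ is
spanned by $S$ and $\partial_t+T$. Their bracket belongs to the kernel and is
tangent to $X$, so it vanishes. Their joint flow from $s=t=0$ is therefore
$f_{s,t}$, and it preserves $i\ddbar\phi$. The orbit map sends
$\partial_{\bar\tau}$ to $\bar V$, so it is holomorphic. Pulling $\ddbar b$ back
by this map gives \eqref{straight}.
\end{proof}

Differentiating in $y$, we see that for every $\xi\in T_yX$
\begin{equation}\label{variation}
(df_{s,t}\,\xi)^{1,0}\ \text{ is holomorphic in } s+it .
\end{equation}
The polarizations $\cP_{s,t}=(df_{s,t})^{-1}T^{0,1}X$ of $(X,\omega_0)$ are thus
the analytic continuation of the family $\cP_{0,t}=(\theta_{-t})_*T^{0,1}X$
obtained in real time.

\subsection{Evolution of the canonical form}
The following identity for the induced metric on $K_X$ is classical for
Monge--Amp\`ere foliations; compare \cite{BB79}.

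\begin{lemma}\label{lem-can}
One has $\cL\psi^0=-|\mu|^2$.
\end{lemma}

\begin{proof}
Locally $\psi^0=-\log\det g+\mathrm{const}$, with $g=(\phi_{i\bar j})$. Fix a
point. After a change of coordinates that is holomorphic in $\tau$ and affine in
$x$, we may assume that $g=I$, $\phi_{\tau\bar j}=0$ and $\phi_{\tau i\bar j}=0$
at that point. There $V=\partial_\tau$ and
$\cL\log\det g=\sum_l\phi_{\tau\bar\tau l\bar l}$. Apply
$\sum_l\partial_l\partial_{\bar l}$ to the equation
$\phi_{\tau\bar\tau}=g^{i\bar j}\phi_{i\bar\tau}\phi_{\tau\bar j}$. At our point
the result is $\sum_{j,l}|\phi_{\tau\bar j\bar l}|^2=|\mu|^2$.
\end{proof}

\section{Analytic results}

\subsection{Integrals along the real-time flow}
In this subsection we identify $b$ with $\tilde b$, so that
$\cL=\partial_s^2+T_0^2$. The Dirichlet Green function of
$-\partial_s^2-\partial_t^2$ on the strip is
\begin{equation}\label{green}
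\Gamma(s,s',t)=\sum_{j\ge1}\frac{e^{-j\pi|t|}}{j\pi}\sin(j\pi s)\sin(j\pi s').
\end{equation}
It is nonnegative, with total mass $s(1-s)/2$. For $|t|\ge1$ it is smooth, and
all its derivatives are $O(e^{-\pi|t|})$. For a continuous function $\varrho$ put
\[
\cG\varrho(s,y)=-\int_0^1\!\!\int_\RR\Gamma(s,s',t)\,
\varrho(s',\theta_ty)\,dt\,ds' .
\]
This function is continuous and vanishes for $s=0,1$. It solves
$\cL\cG\varrho=\varrho$ in the sense of distributions along each orbit. The
amplitude \eqref{amp} is $a=\cG(\frac12|\mu|^2)$.

Since the derivatives of $\theta_t$ may grow exponentially, $\cG\varrho$ need not
be smooth across the orbits. We therefore stop the flow at a finite time. Fix
$\varsigma\in C_c^\infty(\RR)$ equal to $1$ on $[-1,1]$. For $R\ge1$, define
$\cG_R$ as $\cG$, but with the kernel $\varsigma(t/R)\Gamma$.

\begin{lemma}\label{lem-green}
If $\varrho\in C^2$, then $\cG_R\varrho$ is of class $C^2$ on $[0,1]\times X$,
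vanishes for $s=0,1$, and satisfies
\[
\|\cG_R\varrho-\cG\varrho\|_0+\|\cL\cG_R\varrho-\varrho\|_0
\le Ce^{-\pi R}\|\varrho\|_0 .
\]
If $\phi$ and $\varrho$ are smooth, then $\cG_R\varrho$ is smooth and
$\|\cG_R\varrho\|_{C^4}\le Ce^{CR}$, where $C$ may depend on $\varrho$.
\end{lemma}

\begin{proof}
Along each orbit,
\begin{equation}\label{trunc}
\partial_s^2\cG_R\varrho=\varrho+\mathcal E_R\varrho-T_0^2\cG_R\varrho .
\end{equation}
The kernel of $\mathcal E_R$ consists of the terms in which a derivative falls on
the cutoff. It is smooth and supported in $R\le|t|\le CR$, and its derivatives
are $O(e^{-\pi|t|})$. This gives the inequality.

The kernels $\Gamma$ and $\partial_s\Gamma$ are uniformly integrable in $(s',t)$,
and $t$ ranges over a bounded interval. Hence $\cG_R\varrho$ and
$\partial_s\cG_R\varrho$ may be differentiated twice in $y$ under the integral,
with continuous results. Equation \eqref{trunc} supplies the remaining second
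derivative. In the smooth case the same argument applies to all orders, and the
bound follows from $\|\theta_t\|_{C^m}\le C_me^{C_m|t|}$.
\end{proof}

\subsection{Almost flat paths of Hermitian forms}\label{sec-comp}
For a $C^2$ path $H_s$ of positive Hermitian forms on a finite-dimensional space,
let $\cR_s$ be the Hermitian form with matrix $\dot HH^{-1}\dot H-\ddot H$. It is
the curvature of $H$ as a metric over the strip.

\begin{lemma}\label{lem-comp}
Let $H_s$ be such a path on $E_k$. Suppose that $|\cR_s(u)|\le\epsilon H_s(u)$
for all $s$ and $u$, and that $|\log(H_j(u)/G_j(u))|\le\delta$ for $j=0,1$ and
$u\neq0$. Then
\[
\big|\log\big(H_s(u)/G_s(u)\big)\big|\le\delta+\tfrac12\epsilon\,s(1-s).
\]
\end{lemma}

\begin{proof}
The path $H'_s=e^{-\epsilon s(1-s)/2}H_s$ has nonpositive curvature. By the
Cauchy--Schwarz inequality, $H'_s(u(\tau))$ is then subharmonic for every
holomorphic $u(\tau)$. Take $u(\tau)=e^{\tau\Lambda}u_0$. This section is bounded
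on the strip, and $G_s(u(\tau))$ is constant. The maximum principle gives
$H'_s\le e^\delta G_s$. For the opposite inequality, apply the same argument to
the dual forms, whose curvature has the opposite sign.
\end{proof}

\section{Lifting the flow to the quantum bundle}\label{sec-quantum}

\subsection{The curvature of the quantum bundle}\label{sec-curv}

\begin{proposition}\label{prop-curv}
Let $\psi_s$ be a smooth path of weights on $K_X^{-1}$ with
$\|\psi\|_{C^4}\le k^{1/4}$, and let $\Phi=k\phi+\psi$. For $k$ large, the
curvature of $H_s=H_{\Phi_s}$ satisfies
\[
\Big|\cR_s(u)-\int_X\big(\cL\psi+\tfrac12|\mu|^2\big)|u|^2e^{-\Phi}d\lambda\Big|
\le Ck^{-1/2}H_s(u),
\]
with $C$ independent of $\psi$, $s$ and $u$.
\end{proposition}

\begin{proof}
Fix $s$, write $\|u\|^2=H_s(u)$, and let $\Pi$ be the orthogonal projection onto
$E_k$. We first show that
\begin{equation}\label{curv1}
\cR_s(u)=\int_X\big(c(\Phi)+\tfrac12|\mu_\Phi|^2\big)|u|^2e^{-\Phi}d\lambda
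+O(k^{-1})\|u\|^2 .
\end{equation}
The constant will depend only on a $C^4$ bound for $\Phi/k$ and a lower bound for
$i\ddbar\Phi_s/k$. For fixed $k$, both $\cR_s(u)$ and the integral are continuous
in $\Phi\in C^4$, so we may suppose that $\Phi$ is smooth. Differentiation under
the integral gives
\[
\cR_s(u)=\int_X\ddot\Phi\,|u|^2e^{-\Phi}d\lambda-\|(1-\Pi)(\dot\Phi u)\|^2 .
\]

Give $X$ the K\"ahler metric $i\ddbar\Phi_s$. Give $L^k$ the metric for which the
$L^2$ norm is $\|\cdot\|$, so that $L^k\otimes K_X^{-1}$ has curvature equal to
the K\"ahler form. The metric identifies $L^k$-valued $(0,1)$-forms with sections
of the holomorphic bundle $N=T^{1,0}X\otimes L^k$. It takes
$\dbar(\dot\Phi u)$ to $\beta=W_\Phi\otimes u$. By the Bochner--Kodaira formula,
it takes the Dolbeault Laplacian to $1+D$, where $D=\dbar^*\dbar$ acts on
sections of $N$. Since $(1-\Pi)(\dot\Phi u)$ is the minimal solution of its
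$\dbar$-equation,
\[
\|(1-\Pi)(\dot\Phi u)\|^2=\langle(1+D)^{-1}\beta,\beta\rangle
=\|\beta\|^2-\langle(1+\Box)^{-1}\eta,\eta\rangle .
\]
Here $\eta=\dbar\beta=\mu_\Phi\otimes u$, and $\Box$ is the Dolbeault Laplacian
on $N$-valued $(0,1)$-forms. We have used that $\dbar$ commutes with the
Laplacians. We arrive at Berndtsson's formula
\[
\cR_s(u)=\int_Xc(\Phi)|u|^2e^{-\Phi}d\lambda
+\langle(1+\Box)^{-1}\eta,\eta\rangle .
\]

A second application of the Bochner--Kodaira formula gives
$\Box=\bar\nabla^*\bar\nabla+1+\mathrm{Rm}$. Here $\bar\nabla$ is the $(0,1)$
part of the covariant derivative, and $\mathrm{Rm}$ is a contraction of the
curvature tensor of $i\ddbar\Phi_s$. This metric is $k$ times a metric with
bounded $C^2$ norm and bounded inverse. Hence $|\mathrm{Rm}|\le C/k$ and
$|\bar\nabla\mu_\Phi|^2\le C/k$. Since $u$ is holomorphic,
$\bar\nabla\eta=(\bar\nabla\mu_\Phi)\otimes u$. It follows that
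\[
\Box\ge1-C/k,\qquad \langle(\Box-1)\eta,\eta\rangle\le Ck^{-1}\|u\|^2 .
\]
For $x\ge1-C/k\ge0$ we have $|(1+x)^{-1}-\frac12|\le|x-1|\le x-1+2C/k$. The
spectral theorem now gives
$\langle(1+\Box)^{-1}\eta,\eta\rangle=\frac12\|\eta\|^2+O(k^{-1})\|u\|^2$, which
proves \eqref{curv1}.

Finally, $V$ lies in the kernel of $\ddbar\phi$. The description of $c(\Phi)$ as
a minimum therefore gives $c(\Phi)=\cL\psi+O(\|\psi\|_{C^2}^2/k)$. Also
$|\mu_\Phi|^2=|\mu|^2+O(\|\psi\|_{C^3}/k)$. Both errors are $O(k^{-1/2})$.
\end{proof}

\begin{remark}
The coefficient $\frac12$ is the half-form correction. By Lemma \ref{lem-can},
the integrand in Proposition \ref{prop-curv} vanishes when $\psi$ is locally
$\frac12\psi^0$ plus a weight that is harmonic along the orbits. Matching the two
endpoints is therefore a Dirichlet problem on each complexified orbit.
\end{remark}

\subsection{The limit $k\to\infty$}

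\begin{theorem}\label{thm-C0}
The functions $a_k=k(\phi^{(k)}-\phi)$ converge to $a$ uniformly on
$[0,1]\times X$. If $\phi$ is smooth, then $\|a_k-a\|_0\le Ck^{-\kappa}$ for some
$\kappa>0$.
\end{theorem}

\begin{proof}
Let $\psi$ be as in Proposition \ref{prop-curv} and put $b=\psi-\psi^0$. Suppose
that
\[
\big\|\cL b-\tfrac12|\mu|^2\big\|_0\le\epsilon,\qquad
|b|\le\delta\ \text{ for } s=0,1 .
\]
By Lemma \ref{lem-can}, the first condition says that
$|\cL\psi+\frac12|\mu|^2|\le\epsilon$. Proposition \ref{prop-curv} and Lemma
\ref{lem-comp} then show that $H_s=H_{k\phi_s+\psi_s}$ satisfies
\[
|\log B_{H_s}-\log B_{G_s}|\le\delta+\epsilon+Ck^{-1/2}.
\]
Lemma \ref{lem-peak} gives
$\log B_{H_s}=k\phi_s+b+n\log(k/2\pi)+O(k^{-1/3})$. Hence
\begin{equation}\label{key}
\|a_k-b\|_0\le\delta+\epsilon+Ck^{-1/3}.
\end{equation}

Now let $\delta>0$ be given. Choose $\varrho\in C^2$ within $\delta$ of
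$\frac12|\mu|^2$. By Lemma \ref{lem-green}, for $R$ large the $C^2$ function
$b'=\cG_R\varrho$ satisfies $\|b'-a\|_0\le\delta$ and
$\|\cL b'-\varrho\|_0\le\delta$. Approximate $\psi^0+b'$ in $C^2$ by a smooth
$\psi$, so that $\|b-b'\|_0+\|\cL(b-b')\|_0\le\delta$. This $\psi$ does not
depend on $k$, so \eqref{key} applies for all large $k$, with $\epsilon=3\delta$.
We obtain $\limsup_k\|a_k-a\|_0\le6\delta$, which proves the first assertion.

If $\phi$ is smooth, take $b=\cG_R(\frac12|\mu|^2)$ with $R=r_0\log k$. For small
$r_0>0$, Lemma \ref{lem-green} gives $\|\psi^0+b\|_{C^4}\le k^{1/4}$ when $k$ is
large. Then \eqref{key} holds with $\delta=0$ and $\epsilon=Ck^{-\pi r_0}$, and
$\|b-a\|_0\le Ck^{-\pi r_0}$.
\end{proof}

\subsection{Convergence of derivatives}
Theorem \ref{thm-C0} says that the oscillation of $\phi^{(k)}-\phi$ at the scale
$k^{-1/2}$ is $o(1/k)$. To pass to second derivatives we need a bound on the
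third. In the interior this comes from the Cauchy estimates. Near $s=0$ and $s=1$
we also use the following lemma.

Let $\mathsf k_z\in E_k$ be the vector that represents evaluation at $z$ with
respect to $G_0$, in a local frame. In this subsection all norms and scalar
products on $E_k$ refer to $G_0$.

\begin{lemma}\label{lem-moment}
The operator $A_z=k^{-1/2}(\Lambda-k\dot\phi_0(z))$ satisfies
$\|A_z^2\mathsf k_z\|\le C\|\mathsf k_z\|$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop-curv} and Lemma \ref{lem-comp} to the smooth path
$\psi=(1-s)\psi^0_0+s\psi^0_1$. It has the correct endpoints, so
$e^{-Cs}G_s\le H_s\le e^{Cs}G_s$. Differentiating at $s=0$, we find
\[
\|\Lambda-k\,\Pi_0\dot\phi_0\Pi_0\|\le C .
\]
Put $m=\sqrt k\,(\dot\phi_0-\dot\phi_0(z))$ and $M=\Pi_0m\Pi_0$. Then
$\|A_z-M\|\le Ck^{-1/2}$, and both operators have norm $O(\sqrt k)$. Hence
$\|A_z^2-M^2\|\le C$.

We have $|m(y)|\le C\sqrt k\,d(y,z)$. By \eqref{decay} and Lemma \ref{lem-peak},
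the section $\mathsf k_z/\|\mathsf k_z\|$ has pointwise norm at most
$Ck^{n/2}e^{-c\sqrt k\,d(\cdot,z)}$. Multiplication by $m$ and application of
$\Pi_0$ each preserve a bound of this form, with a smaller $c$. Thus
$\|M^2\mathsf k_z\|\le C\|\mathsf k_z\|$.
\end{proof}

\begin{lemma}\label{lem-third}
All third derivatives of $\phi^{(k)}$ in $(s,x)$ are $O(\sqrt k)$, uniformly on
$[0,1]\times X$.
\end{lemma}

\begin{proof}
Fix $(s_0,z_0)$. Exchanging the endpoints if necessary, we may assume that
$s_0\le\frac12$. Write $s=s_0+\sigma/\sqrt k$ and $z=z_0+w/\sqrt k$. Let $q$ be
an affine holomorphic function such that $2\Re q$ is the first-order Taylor
polynomial of $\phi_{s_0}$ at $z_0$. Put
\[
A=k^{-1/2}\big(\Lambda-k\dot\phi(s_0,z_0)\big),\qquad
v(w)=(2\pi/k)^{n/2}e^{-k\overline{q(z)}}e^{s_0\Lambda/2}\mathsf k_z .
\]
The vector $v(w)$ is antiholomorphic in $w$, and
\[
\beta(\sigma,w):=\langle e^{\sigma A}v(w),v(w)\rangle
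=\exp\big(k(\phi^{(k)}-\ell)(s,z)\big),
\]
where $\ell$ is the first-order Taylor polynomial of $\phi$ at $(s_0,z_0)$. By
Theorem \ref{thm-C0},
\begin{equation}\label{beta}
|\log\beta|\le C\qquad\text{for } |\sigma|\le1,\ |w|\le1,\ s\ge0 .
\end{equation}

We claim that $\langle|A|^3v(w),v(w)\rangle\le C$ for $|w|\le1$. The positive
part of the spectrum of $A$ is controlled by \eqref{beta} with $\sigma=1$. If
$\sqrt k\,s_0\ge1$, the negative part is controlled in the same way with
$\sigma=-1$.

Suppose that $\sqrt k\,s_0<1$, and put $v_0=e^{-\sqrt k\,s_0A/2}v(w)$. This
vector is a multiple of $\mathsf k_z$, and it is bounded by \eqref{beta} at
$s=0$. The operator $A-A_z$ is a bounded scalar, so Lemma \ref{lem-moment} gives
$\|A^2v_0\|\le C$. On the negative half-line the spectral measure of $v(w)$ is at
most that of $v_0$. This proves the claim.

The antiholomorphic function $(1+|A|^3)^{1/2}v(w)$ is thus bounded on the unit
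ball, and its derivatives at $0$ are bounded. Every derivative of $\beta$ of
order at most three at the origin has the form
$\langle A^j\dbar^\alpha v,\dbar^{\alpha'}v\rangle$ with $j\le3$. Hence all of
them are bounded. By \eqref{beta}, so are the third derivatives of $\log\beta$.
These equal $k^{-1/2}$ times the third derivatives of $\phi^{(k)}$.
\end{proof}

\begin{theorem}\label{thm-C2}
One has $\phi^{(k)}-\phi\to0$ in $C^2([0,1]\times X)$. In particular,
$i\ddbar\phi^{(k)}_s\to\omega_s$ uniformly.
\end{theorem}

\begin{proof}
Put $u_k=\phi^{(k)}-\phi=a_k/k$, and fix $\epsilon\in(0,1)$. Every point lies in
a coordinate cube $Q\subset[0,1]\times X$ of side $r=\epsilon/\sqrt k$. Taylor's
formula and the equivalence of norms on quadratic polynomials give
\[
r\sup_Q|\nabla u_k|+r^2\sup_Q|\nabla^2u_k|
\le C\big(\operatorname{osc}_Qu_k+r^3\sup_Q|\nabla^3u_k|\big).
\]
By Theorem \ref{thm-C0} and the uniform continuity of $a$, we have
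$\operatorname{osc}_Qu_k=o(1/k)$, uniformly in $Q$. Together with Lemma
\ref{lem-third}, this gives $\limsup_k\|u_k\|_{C^2}\le C\epsilon$. Since
$\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\section{Hyperbolic orbits and loss of smoothness}\label{sec-loss}

\begin{lemma}\label{lem-smooth}
If $\phi$ is smooth and $\phi^{(k)}-\phi$ is bounded in $C^l([0,1]\times X)$ for
every $l$, then $a$ is smooth.
\end{lemma}

\begin{proof}
We have $\|a_{2k}-a_k\|_{C^l}\le C_lk$ and, by Theorem \ref{thm-C0},
$\|a_{2k}-a_k\|_0\le Ck^{-\kappa}$. Interpolation gives
\[
\|a_{2k}-a_k\|_{C^p}\le C_{p,l}\,k^{-\kappa(1-p/l)+p/l}.
\]
For fixed $p$ and large $l$ the exponent is negative. Hence $a_k$ converges in
$C^p$ along the powers of $2$.
\end{proof}

Let $X=\CC/2\pi(\ZZ+i\ZZ)$, with coordinate $z=x+iy$. Let $L$ have degree one,
and let $\phi_0$ have curvature $\omega_0=dx\wedge dy/2\pi$. Consider the initial
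velocity
\[
\dot\phi_0=\frac\epsilon\pi\sin x\sin y,\qquad \epsilon=\frac\pi{2m},
\]
where $m\ge3$ is an integer. The Cauchy--Kovalevskaya theorem solves \eqref{geo}
for a short time, and rescaling time rescales $\epsilon$. For $m$ large we
therefore obtain a real-analytic regular geodesic on $[0,1]$.

\begin{theorem}\label{thm-loss}
For this geodesic $a$ is not smooth. Consequently $\phi^{(k)}-\phi$ is unbounded
in $C^l([0,1]\times X)$ for some $l$.
\end{theorem}

\begin{proof}
We compute the polarization in real time along a separatrix and then continue it
analytically. The Hamiltonian field is
\[
T_0=\epsilon(\sin x\cos y\,\partial_x-\cos x\sin y\,\partial_y).
\]
On the line $y=0$ use the coordinate $r=\tan(x/2)$, in which
$T_0=\epsilon r\partial_r$. Along the orbit of a point with $r>0$, the
differential $d\theta_t$ sends $\partial_x$ to $p\,\partial_x$ and $\partial_y$
to $p^{-1}\partial_y$, where
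\[
p=\frac{\sin x(t)}{\sin x(0)}=\frac{\cosh(\log r)}{\cosh(\log r+\epsilon t)}.
\]
By \eqref{variation}, the $dz$-components of $df_{s,t}\partial_x$ and
$df_{s,t}\partial_y$ are $p$ and $i/p$, with $t$ replaced by $t-is$.

Write $\omega_s=\rho\,\omega_0$. The identity $f_{s,t}^*\omega_s=\omega_0$
becomes $\rho\,\Re(\bar p/p)=1$. At the point $(s,F_s(x))$ we thus have, with
$w=\log r-i\epsilon s$,
\[
\rho=\frac{|\cosh w|^2}{\Re\cosh^2w}
=\frac{1+2r^2\cos2\epsilon s+r^4}{2r^2+(1+r^4)\cos2\epsilon s}.
\]

Suppose that $a$ is smooth. By Lemma \ref{lem-can} we have
$\cL\log\rho=|\mu|^2=2\cL a$. Hence the function
$v(s,r)=(\log\rho-2a)(s,F_s(x))$ is smooth up to $r=0$ and satisfies
\[
\partial_s^2v+\epsilon^2(r\partial_r)^2v=0,\qquad v(0,r)=0 .
\]
Its Taylor coefficient $v_m(s)$ of $r^{2m}$ solves $v_m''+\pi^2v_m=0$ with
$v_m(0)=0$, because $2m\epsilon=\pi$. Therefore $v_m(1)=0$.

On the other hand, $a$ vanishes at $s=1$. Define $\vartheta>0$ by
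$\cosh\vartheta=1/\cos2\epsilon$. Then
\[
v(1,r)=\mathrm{const}+\log(1+2r^2\cos2\epsilon+r^4)
-\log(1+2r^2\cosh\vartheta+r^4).
\]
Expanding the logarithms, we get
\[
v_m(1)=\frac{2(-1)^{m-1}}m\big(\cos2m\epsilon-\cosh m\vartheta\big)\neq0 .
\]
This contradiction shows that $a$ is not smooth. The last assertion follows from
Lemma \ref{lem-smooth}.
\end{proof}

\section{The initial value problem}\label{sec-ivp}

Given $\phi_0$ and $h=\dot\phi_0$, let $Q_k=\Pi_0h\Pi_0$ be the Toeplitz operator
on $E_k$. Up to normalization, the quantum potentials of \cite{RZ12} are
\[
\hat\phi^{(k)}_s(z)=\frac1k\log\Big(\Big(\frac{2\pi}k\Big)^n
\langle e^{skQ_k}\mathsf k_z,\mathsf k_z\rangle\Big).
\]
They arise from \eqref{berg} on replacing $\Lambda$ by $kQ_k$. The proof of Lemma
\ref{lem-moment} shows that these two operators differ by a bounded amount. We
now see that this is not enough for the potentials to have the same limit.

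\subsection{A geodesic ray}
Let $X=\CC/\mathbb L$, with $\mathbb L=\sqrt\pi\,(\ZZ+2i\ZZ)$ and $\phi_0=|z|^2$.
The sections of $L^k$ are the entire functions invariant under the commuting
operators
\[
U_\gamma u(z)=e^{k\bar\gamma z-k|\gamma|^2/2}u(z-\gamma),\qquad
\gamma\in\mathbb L .
\]
Choose a smooth concave function $\chi$ on $[0,\infty)$ with $\chi(0)<0$ that
vanishes on $[\pi/100,\infty)$. For $s\ge0$ define $m=m(s,z)\ge0$ and $\phi_s$
near the disc $|z|\le\sqrt\pi/10$ by
\[
|z|^2=me^{-s\chi'(m)},\qquad \phi_s=m+s\big(\chi(m)-m\chi'(m)\big).
\]
Since $\chi''\le0$, the function $m$ is smooth in $|z|^2$, with positive
derivative. This derivative equals $(\phi_s)_{z\bar z}$. Outside the disc
$\phi_s=\phi_0$, so $\phi_s$ defines a smooth positively curved metric on $L$.
As a function of $\log|z|^2$, it is the Legendre transform of
$m\log m-m-s\chi(m)$, which is affine in $s$. Hence $\phi_s$ solves \eqref{geo}
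for all $s\ge0$. Its initial velocity is $h=\chi(|z|^2)$, and
$\phi_s(0)=s\chi(0)$.

\subsection{Failure of convergence}

\begin{theorem}\label{thm-ivp}
For every $s\ge0$ one has $\liminf_k\hat\phi^{(k)}_s(0)\ge-\pi$. Hence no
subsequence of $\hat\phi^{(k)}_s(0)$ converges to $\phi_s(0)$ when
$s>\pi/|\chi(0)|$.
\end{theorem}

\begin{proof}
Let $e_j=(k/2\pi)^{1/2}(\sqrt kz)^j/\sqrt{j!}$ be the standard orthonormal basis
of the Fock space on $\CC$, and let $P$ be the projection onto that space. Regard
$h$ as a function on $\CC$ supported in one disc. Then $P|h|P=D^2$, where $D$ is
positive and diagonal. Its entries $D^2e_j=\delta_je_j$ satisfy
$\delta_j\to|\chi(m)|$ as $k\to\infty$ and $j/k\to m$.

Put $p_j=\sum_\gamma U_\gamma e_j\in E_k$. Unfolding the integral over $X$ shows
that $\langle u,p_j\rangle$ is the coefficient of $e_j$ in the Taylor series of
$u$. Thus $\mathsf k_0=(k/2\pi)^{1/2}p_0$. Also $-Q_k=JJ^*$, where $J$ is the
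operator from the Fock space to $E_k$ with $Je_j=\sqrt{\delta_j}\,p_j$. We have
\[
M:=J^*J=D^2+N,\qquad N=\sum_{\gamma\neq0}DU_\gamma D,
\]
and therefore
\begin{equation}\label{toe}
\frac{2\pi}k\langle e^{skQ_k}\mathsf k_0,\mathsf k_0\rangle
=\delta_0^{-1}\langle Me^{-skM}e_0,e_0\rangle .
\end{equation}

We need two estimates on $N$. First, the norm of $DU_\gamma D$ equals that of
$|h|^{1/2}U_\gamma P|h|^{1/2}$. The kernel of $U_\gamma P$ has pointwise norm
$(k/2\pi)e^{-k|z-w-\gamma|^2/2}$. Hence
\begin{equation}\label{Nup}
\|N\|\le Ck\sum_{\gamma\ne0}e^{-k(|\gamma|-\sqrt\pi/5)^2/2}
\le Ck\,e^{-0.32\pi k}.
\end{equation}
Second,
\[
\langle Ne_0,e_j\rangle=\sqrt{\delta_0\delta_j}\,
\sum_{\gamma\neq0}e^{-k|\gamma|^2/2}\frac{(\sqrt k\,\bar\gamma)^j}{\sqrt{j!}} .
\]
Let $j\le\pi k/50$ be even. The terms with $\gamma=\pm\sqrt\pi$ are equal, and
each is at least $e^{-\pi k/2}$. The ratio of any other term to these has modulus
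at most $e^{-k(|\gamma|^2-\pi)/4}$. So, for large $k$,
\begin{equation}\label{Nlow}
|\langle Ne_0,e_j\rangle|\ge\sqrt{\delta_0\delta_j}\,e^{-\pi k/2}.
\end{equation}

Fix $0<b<|\chi(0)|$. Choose a smooth function $0\le f\le1$ supported in $[b/2,b]$
with $f(3b/4)=1$. Choose $m<\pi/100$ with $|\chi(m)|=3b/4$, and even integers $j$
with $j/k\to m$. Write $f$ as a Fourier integral and apply Duhamel's formula
twice. This gives
\[
\langle f(M)e_0,e_j\rangle
=\frac{f(\delta_j)-f(\delta_0)}{\delta_j-\delta_0}\,\langle Ne_0,e_j\rangle
+O(\|N\|^2),
\]
with a constant depending only on $f$. The difference quotient has a nonzero
limit. By \eqref{Nup}, the error is $o(e^{-\pi k/2})$. Hence \eqref{Nlow} gives
$\|f(M)e_0\|\ge c\,e^{-\pi k/2}$ for some $c>0$.

The right side of \eqref{toe} is therefore at least $c'e^{-skb}e^{-\pi k}$, with
$c'>0$. This shows that $\liminf_k\hat\phi^{(k)}_s(0)\ge-sb-\pi$, and we let $b$
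tend to $0$.
\end{proof}

\end{document}
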